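\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Thick boundary layers and the absence of an algebraic rate\\ in the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
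\maketitle

\begin{abstract}
We consider the three dimensional Navier Stokes equations above a flat no-slip wall, with a constant outer flow. For every $0<\beta<1/2$ and every $N$, we construct smooth bounded solutions, with a force smaller than $\nu^N$ in $H^N$, whose boundary layer has thickness $\nu^{1-\beta}$ initially and $\nu^\beta$ at every positive time. The wall friction and the dissipation are also of order $\nu^\beta$. Hence the inviscid limit has no algebraic rate in the energy norm, even for forces which vanish to all orders. The same construction gives plane Couette flows which dissipate energy at the rate $\nu^\beta$ for all times.
\end{abstract}

\section{Introduction}

This paper deals with the vanishing viscosity limit of the equations
\begin{equation}\label{NS}
\partial_t u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu-\nu\Delta u^\nu=f^\nu,\qquad \nabla\cdot u^\nu=0,
\end{equation}
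for $(x,y)\in\TT^2$ and $z\ge0$, with the no-slip condition
\begin{equation}\label{noslip}
u^\nu=0\quad\hbox{on}\quad z=0 .
\end{equation}
Here $\TT=\RR/2\pi\mathbb Z$ carries the normalized measure. The Euler flow is the constant field $e_x=(1,0,0)$. Assume that $u^\nu(0)-e_x\to0$ in $L^2$ and that $f^\nu\to0$ in $L^1_tL^2$. The basic question is whether $u^\nu(t)-e_x$ tends to $0$ in $L^2$, and how fast. By Kato's criterion \cite{Kato}, convergence is equivalent to the vanishing of the dissipation $\nu\int\|\nabla u^\nu\|_{L^2}^2dt$. It is not known in general. Unconditional estimates, such as those of Vasseur and Yang \cite{VY}, bound the squared error in the limit by a multiple of $t$.

Prandtl's theory predicts a layer of thickness $\sqrt\nu$. The squared error, the friction and the dissipation are then of order $\sqrt\nu$. The inviscid limit has been justified under analytic or Gevrey assumptions near the wall \cite{SC,Mae,KVW,GMM}. Without such assumptions the layer may be unstable, as Grenier showed in \cite{Gre}. Grenier and Nguyen obtained pointwise bounds on the Green function of the Orr Sommerfeld equations \cite{GN1}, and used them in \cite{GN2} to prove that perturbations and forces of size $\nu^N$ can change a Prandtl layer by $O(1)$ in $L^\infty$. Bian and Grenier \cite{BG} described the first secondary instabilities. In these works the energy of the perturbation does not exceed the order $\sqrt\nu$ of the laminar layer. Turbulent layers behave quite differently: the empirical friction law decays only like $|\log\nu|^{-2}$. We refer to \cite{NW,CB} for the situation in two dimensions.

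We show that every exponent between Prandtl's value $1/2$ and the value $0$ occurs. As in \cite{GN2,BG}, a force of size $\nu^N$ is allowed.

\begin{theorem}\label{main}
Let $0<\beta<1/2$ and $N\ge1$. For $\nu$ small enough there exists a smooth solution of \eqref{NS}--\eqref{noslip} on $0\le t\le1$, with $|u^\nu|\le2$, such that
\begin{equation}\label{data}
\sup_{0\le t\le1}\|f^\nu(t)\|_{H^N}\le\nu^N,\qquad |u^\nu(0)-e_x|\le Ce^{-cz/\nu^{1-\beta}},
\end{equation}
where $C,c>0$ do not depend on $\nu$, and such that, for every $0<t\le1$, as $\nu\to0$,
\begin{equation}\label{concl}
\|u^\nu(t)-e_x\|_{L^2}^2\sim\frac{\nu^\beta t}{4},\qquad
\nu\int_0^t\|\nabla u^\nu\|_{L^2}^2\sim\frac{3\nu^\beta t}{8}.
\end{equation}
Moreover $\nu\partial_zu^\nu=(\frac12+o(1))\nu^\beta e_x$ on the wall, uniformly in $(t,x,y)$.
\end{theorem}

The initial layer is thinner than Prandtl's layer, and its energy $O(\nu^{1-\beta})$ is much smaller than the energy dissipated later, which is drawn from the Euler flow. Taking $\beta=1/k$ and $N=k$, with $k\to\infty$ slowly as $\nu\to0$, we obtain the following.

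\begin{cor}\label{norate}
There is a family of smooth, uniformly bounded solutions of \eqref{NS}--\eqref{noslip} such that $\sup_t\|f^\nu\|_{H^N}=O(\nu^N)$ for all $N$ and
$$
\|u^\nu(0)-e_x\|_{L^2}\le\nu^{1/2-o(1)},\qquad \|u^\nu(1)-e_x\|_{L^2}\ge\nu^{o(1)} .
$$
In particular, for every $\vartheta>0$ and every $C$, the following estimate is false:
$$
\|u^\nu(1)-e_x\|_{L^2}\le C\big(\nu+\|u^\nu(0)-e_x\|_{L^2}+\|f^\nu\|_{L^1L^2}\big)^\vartheta .
$$
\end{cor}

Our flows can be maintained for all times. In plane Couette flow the laminar dissipation is $\nu$, whereas the upper bounds of Busse \cite{Bus} and of Doering and Constantin \cite{DC} are independent of $\nu$. The exponent in these bounds cannot be improved by any argument which tolerates a force of size $\nu^N$.

\begin{theorem}\label{couette}
Let $0<\beta<1/2$ and $N\ge1$. For $\nu$ small enough there is a smooth solution of \eqref{NS} on $\RR\times\TT^2\times[0,1]$, with $u^\nu=0$ on $z=0$, $u^\nu=e_x$ on $z=1$, $|u^\nu|\le2$ and $\sup_t\|f^\nu\|_{H^N}\le\nu^N$, such that $\nu\partial_zu^\nu=(\frac12+o(1))\nu^\beta e_x$ on both walls, uniformly in time. The long time averages of $\nu\|\nabla u^\nu\|_{L^2}^2$ equal $(\frac12+o(1))\nu^\beta$.
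\end{theorem}

These results do not reach $\beta=0$, which would disprove the inviscid limit itself. The force is not zero, and the initial data depend on $\nu$ inside their thin layer. The construction uses the third dimension in an essential way.

Let us describe the mechanism. We prescribe a monotone mean profile, and we have to produce the Reynolds stress which drives it, at all distances from the wall. On small scales the profile looks like the Couette flow $(z,0,0)$, which has no exponential instability. We use instead a closed cycle of transient amplifications, with a small amplitude $a$ and a long time $T$.
\begin{itemize}
\item A two dimensional \emph{wave}, with vorticity $a\cos(x-tz)$ in a thin horizontal band, induces almost no velocity, except near $t=0$. This is Orr's mechanism \cite{Orr}.
\item Outside the band we place a \emph{streak}, namely a field $(w,0,v)\cos\mu y$ with $\mu$ very large. Near $t=0$ the wave changes $v$ by roughly $-a^2w$. This is the effect found by Craik \cite{Cra} for steady waves; see also \cite{PW}.
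\item During a time $T$ the shear changes $w$ by $-Tv$ (lift-up, \cite{EP}). Each wave thus multiplies the streak by roughly $a^2T\gg1$. A fixed number of waves amplifies it by any given power of $\nu^{-1}$, after which it decays by viscosity.
\item A streak of final size $\theta$ transfers a momentum $\theta^2$ towards the wall. If it is modulated with a vertical wave number of order $T$, its stress also creates two dimensional vorticity of size $T^2\theta^2$. For $T^2\theta^2=a$ it is still weakly nonlinear, and it can both create the waves needed by later streaks and remove those which have been used.
\end{itemize}
Regeneration cycles built on these effects are classical in the physics of wall turbulence \cite{HKW,Jim}. The realization of a prescribed stress by oscillations comes from convex integration \cite{DS}. The idea of obtaining this stress from oscillations which start from a negligible seed, are amplified by the flow and are then killed by viscosity is due to OpenAI \cite{OA}; see the account of Lei and Ren \cite{LR}. There the amplifier is a centrifugal instability of the background. Here the amplifier has to be rebuilt by the oscillations themselves, which is the purpose of the last step above.

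Section \ref{sec2} fixes the mean flow and the positions of the waves and streaks. Section \ref{sec3} solves the linear problems. In Section \ref{sec4} we build an approximate solution and bound its error, and in Section \ref{sec5} we reduce the error by iteration. Theorem \ref{couette} is proved in Section \ref{sec6}.

\section{Mean flow and scales}\label{sec2}

\subsection{Parameters}

We set
\begin{equation}\label{param}
\tau=\nu^\beta,\quad\delta=\frac\nu\tau,\quad T=\tau^{-1/20},\quad\eps=T^{-1/10},\quad a=\eps^2,\quad\theta=\frac\eps T,\quad G=a^2T=\eps^{-6},
\end{equation}
and we fix an integer $m$ such that $G^{-m}\le\nu^{3N+6}$. Finally
$$
h=\nu^\gamma,\qquad\kappa=T/h,
$$
where $\gamma>0$ is chosen last. The proof produces finitely many factors $h^{-C}$, with $C$ depending on $m$ but not on $\gamma$. We take $\gamma$ so small that all of them are less than $\eps^{-1/8}$. We fix a smooth even function $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-3/4,3/4]$.

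\subsection{The mean profile}

Choose smooth functions $A$ on $\RR_+$ and $A_+$ on $\RR$, with $A'<0<A_+'$, such that
$$
A(s)=1-s/2\quad(s\le1/2),\qquad A_+(s)=e^s/4\quad(s\le0),
$$
$$
A(s)-\tfrac12=\tfrac12-A_+(s)=1/\log s\quad(s\hbox{ large}).
$$
We require that $\frac12+A'$ be positive for $s>1/2$, that $A_+-A_+'$ be positive for $s>0$, and that these two functions be increasing just to the right of these points. Let $\Theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/3]$, with $\Theta(1-s)=1-\Theta(s)$. With $\hat t_0$ a large constant, we put $\hat z=z/\delta$, $\hat t=\hat t_0+\tau t/\delta$ and
\begin{equation}\label{U0}
1-U^0=\Theta(\hat z/\hat t)\,A(\hat z)+\big(1-\Theta(\hat z/\hat t)\big)A_+(\hat t-\hat z).
\end{equation}
Since $A>1/2>A_+$, we have $\partial_{\hat z}U^0>0$ and $\partial_{\hat t}U^0\le0$. Let
$$
\Sigma=-\int_{\hat z}^\infty\partial_{\hat t}U^0,\qquad F^0=\tau(\Sigma-\partial_{\hat z}U^0).
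$$
Then
\begin{equation}\label{meaneq0}
\partial_tU^0-\nu\partial_z^2U^0=\partial_zF^0 .
\end{equation}
For a fixed large $L$, the function $U^0-1/2$ is odd about $\hat t/2$ on $[L,\hat t-L]$. Hence $\int_0^\infty(1-U^0)d\hat z-\hat t/2$ is constant, and $\Sigma=1/2$ for $\hat z\le\hat t/3$. Moreover $\Sigma=A_+(\hat t-\hat z)$ for $\hat z\ge2\hat t/3$, and $\Sigma$ is monotone in $\hat z$. Thus $F^0/\tau$ equals $\frac12+A'(\hat z)$ in the first region, equals $(A_+-A_+')(\hat t-\hat z)$ in the second, and is at least $1/4$ in between. It follows that $F^0\ge0$ is supported inside the strip
$$
\cS=\{1/4\le\hat z\le\hat t+1\},
$$
and that the \emph{active set} $\cA=\{F^0\ge\eps\tau\}$ has the form $\{s_1\le\hat z\le\hat t-s_2\}$, where the constants $s_1,s_2$ tend to $1/2$ and $0$ as $\nu\to0$.

It is convenient to work for all $t\in\RR$. We keep these definitions for $-\delta/\tau\le t\le2$. Before and after, we freeze $\hat t$ smoothly, on the time scales $\delta/\tau$ and $1$ respectively. Equation \eqref{meaneq0} will only be used for $0\le t\le1$. With $d=\delta(1+\min(\hat z,|\hat t-\hat z|))$ and $S=\partial_zU^0$, we have on $\cS$
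\begin{equation}\label{symb}
\frac{c}{d\log^2\nu}\le S\le\frac Cd,\qquad
d^{k+l}\tau^{-l}\big|\partial_z^k\partial_t^l(U^0,F^0/\tau)\big|\le C_{k,l}.
\end{equation}

\subsection{Local units}

At each point of $\cS$ we define a length $\lambda$ by
\begin{equation}\label{lambda}
S^2\lambda^2\,\theta^2/\kappa=\max(F^0,\eps\tau).
\end{equation}
The \emph{local units} at this point are $\lambda$ for lengths and $1/S$ for times. As $T^3\le\kappa/\theta^2\le T^4$, we have $T^{-10}\le S\lambda\le T^{-8}$. Also $\nu S\le C\tau$. We deduce from \eqref{symb} that, in local units, on the box $|t|\le30\kappa$, $|z|\le1/h$ around the point, $S$ and $\lambda$ vary by a factor $1+O(T^{-7})$, and
\begin{equation}\label{loc}
\partial_zU^0-1=O(T^{-7}),\qquad\partial_tU^0=O(T^{-9}),\qquad F^0=O(\theta^2/\kappa).
\end{equation}
These three bounds are preserved by $h^{-1}\partial_t$ and $h\partial_z$. If the point is in $\cA$, then $F^0\sim\theta^2/\kappa$ on the box. The boundary of $\cA$ moves by $o(1)$ across the box. The viscosity in local units is
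\begin{equation}\label{visc}
\nu_*=\frac{\nu}{S\lambda^2}\le C\eps T^{-3}.
\end{equation}

\subsection{Bursts}

Take a maximal family of points $(t_n^0,z_n)$ of $\cA$ such that the boxes $\{|t|\le\kappa/8,\ |z|\le1/8\}$ around them, in local units, are disjoint. We call the indices $n$ \emph{bursts}, and we round their length units $\lambda_n$ so that $1/\lambda_n$ is an integer. The \emph{cores} $\{|t-t_n^0|\le\kappa/2,\ |z-z_n|\le1/2\}$ cover $\cA$. For $1\le L\le1/h$, a box of size $30\kappa\times L$ contains $O(L)$ of the points. From now on, each formula is written in the units of the burst concerned. Units of neighboring bursts differ by factors $1+o(1)$, and the conversion is understood.

Let $\mathcal N=\mathcal N_0\big(\sum_n\chi(z-z_n)^2\chi((t-t_n^0)/\kappa)\big)$, where $\mathcal N_0$ is smooth and positive with $\mathcal N_0(s)=s$ for $s\ge1$. We set
$$
\rho_n=\mathcal N^{-1}\chi(z-z_n)^2\chi\big((t-t_n^0)/\kappa\big),\qquad\rho=\sum_n\rho_n,
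$$
so that $\rho=1$ on $\cA$.

We choose successively starting times $t_n$, with $|t_n-t_n^0|\le\kappa$, such that the rectangles
$$
Q_n=\{|t-t_n|\le h^{-1/4}T,\ |z-z_n|\le h^{-1/4}\}
$$
are disjoint. This is possible since $O(h^{-1/4})$ other bursts each exclude an interval of length $O(h^{-1/4}T)$, and $h^{-1/2}T\ll\kappa$. The streak of the burst will live in $Q_n\cap\{t\ge t_n,\ |z-z_n|\le1\}$.

Each burst has $m$ \emph{waves} $j$, with times $t_j=t_n+T,\dots,t_n+mT$. For one choice of sign, the set $\{|t-t_n|\le10\kappa,\ 2\le\pm(z-z_n)\le3\}$ lies in $\cA$. We choose the heights $z_j$ of the waves in this range, successively, so that all the sets
$$
\{|t-t_n|\le10\kappa,\ |z-z_j|\le2h^{1/2}\}
$$
are disjoint. At each step $O(m)$ intervals of length $O(h^{1/2})$ are excluded.

For each wave $j$ we select bursts $n_j^-$ and $n_j^+$ whose cores contain $(t_n-5\kappa,z_j)$ and $(t_n+5\kappa,z_j)$. The first will create the wave and the second will remove it. On their rectangles, $3\kappa\le|t-t_j|\le7\kappa$. The \emph{tube} $\cT_j$ is the set $|z-z_j|\le h^{1/2}$, from the starting time of $n_j^-$ to the end of the rectangle of $n_j^+$. The \emph{window} of the wave is
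$$
W_j=\{|t-t_j|\le h^{-2},\ |z-z_j|\le h^{-1/8}\}\subset Q_n .
$$
The following facts result from the disjointness properties. Windows are disjoint, and so are tubes. A streak meets only the $m$ windows of its own burst, at heights $1\le|z-z_j|\le4$. A tube which meets a streak does so during the whole life of the streak. In $\cT_j$, streaks and other windows occur only for $|t-t_j|\ge3T/4$. In $W_j$, the other tubes lie in $|z-z_j|\ge h^{1/2}$.

When we deal with a burst $n$ or a wave $j$, we put the origin at $(t_n,z_n)$ or $(t_j,z_j)$.

\subsection{Function spaces}

All functions depend on $\nu$, and all bounds are uniform in the bursts and waves. Given a list $\cZ$ of vector fields and a weight $B$, we write $f=\cO(B)$ if, in local units,
$$
|\cZ^kf|\le C_{k,s}\,\nu^{-s}B\qquad\hbox{for all }k\ge0,\ s>0 .
$$
We write $f\lesssim B$ if $f=\cO(h^{-C}B)$ with $C$ depending only on $m$. A function is \emph{negligible} if it is $\cO(\nu^p)$ for all $p$. Until Section \ref{sec52}, identities are understood modulo negligible functions. A series whose terms are $\cO(\nu^{p_k})$, with $p_k\to\infty$, then has a sum: we truncate it at an index which tends to infinity slowly enough as $\nu\to0$. Neumann, Picard and Taylor series are summed in this sense, as is usual in asymptotic analysis (compare \cite{Col}). In particular, a loss of derivatives at each step does no harm.

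A function is \emph{concentrated in $W_j$} if, for every $s>0$, it is negligible where $h|t|+|z|\ge\nu^{-s}$. It is \emph{concentrated in $\cT_j$} if it is negligible outside $\cT_j$ and, for every $s>0$, where $|z|\ge h\nu^{-s}$. We use three classes of functions.

\smallskip\noindent
\emph{Mean quantities} are functions of $(t,z)$, with $\cZ=\{h^{-1}\partial_t,h\partial_z\}$. We write $f=\cO_1(B)$, and similarly $f\lesssim_1B$, when the bounds hold for $\int_{|t-t'|\le\kappa}|\cZ^kf(t,z)|\,dt$ at every $(t',z)\in\cS$. This implies $f=\cO(B)$.

\smallskip\noindent
\emph{Profiles} are functions of $(t,x,z,X,Y)$, $2\pi$-periodic in the phases $X$ and $Y$, with
$$
\cZ=\{h^{-1}\partial_t,\ \partial_x,\ h\partial_z,\ \partial_X,\ \partial_Y\}.
$$
We require that $\partial_xf$ be concentrated in the windows and $\partial_Xf$ in the tubes. In $W_i$, the variable $x$ is the abscissa in a frame moving with the wave $i$, and $f$ is $2\pi$-periodic in $x$, in the units of that wave.

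\smallskip\noindent
\emph{Pulses} of the wave $j$ are functions of $(t,X,z)$, for $|t|\le T/2$, $X\in\TT$ and $|z|\le h^{-1/8}$, with
$$
\cZ=\{h^{-1}(\partial_t-z\partial_X),\ \partial_X,\ h\partial_z\}.
$$
For every $s>0$ they are negligible where $|z|\ge\nu^{-s}$ and where $\min(h|t|,|z|/h)\ge\nu^{-s}$. They are evaluated at $X=x-tq(z)$, where $q(z)-z\lesssim\eps$. We write $f^\vee(t,X,z)=f(-t,-X,z)$.

\smallskip
For $|z|\le h\nu^{-s}$, the vector fields of pulses are equivalent to those of profiles, up to factors $\nu^{-s}$. For $h|t|\le\nu^{-s}$, after the substitution $X=x-tq(z)$, they are equivalent to $h^{-1}\partial_t$, $\partial_x$, $h\partial_z$. Therefore, for $|t|\ge h^{-2}$, a pulse is the same thing as a profile concentrated in $\cT_j$. For $|z|\ge h^{1/2}$, it is the same thing as a profile which depends only on $(t,x,z)$ and is concentrated in $W_j$.

We denote averages by $\av{\cdot}_X$, $\av{\cdot}_x$, $\av{\cdot}_Y$, and we set $\Pi_X=1-\av{\cdot}_X$, and so on. Also $\av t=1+|t|$. Planar vectors are written $(b_1,b_2)$ in the directions $(x,z)$.

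\section{Approximate solutions of the linearized equations}\label{sec3}

The two dimensional waves are essentially inviscid, and play the role of slow modes. The streaks oscillate on the viscous scale, and play the role of fast modes.

\subsection{Slow modes}

On pulses, the derivatives in $x$ and $z$ become $\nabla_1=\partial_X$ and $\nabla_2=\partial_z-tq'\partial_X$. Let $\Delta=\nabla_1^2+\nabla_2^2$ and
$$
\cI f(t)=\int_0^tf(t')\,dt'-\frac12\int\operatorname{sgn}(t')\chi(h^2t')f(t')\,dt' ,
$$
the integrals being taken at fixed $(X,z)$.

\begin{lem}\label{lempulse}
Let $f$ be a pulse with $\av f_X=0$, and let $p=0$ or $2$.

(a) If $f\lesssim\av t^p$, then $\Delta^{-1}f$ is a pulse, $\Delta^{-1}f\lesssim\av t^{p-2}$, and $(\Delta^{-1}f)^\vee=\Delta^{-1}f^\vee$.

(b) If $f\lesssim\av t^{p-1}$, then $\cI f$ is a pulse, $\cI f\lesssim\av t^p$, and $(\cI f)^\vee=-\cI f^\vee$.
\end{lem}

\begin{proof}
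The symmetries are immediate. For (a), first let $q=z$, and extend $f$ to $z\in\RR$ by a cutoff. The vector fields commute with $\Delta$. On the mode $e^{ilX}$, the kernel of $\Delta^{-1}$ has modulus $e^{-|l||z-z'|}/2|l|$. This proves the claim for $h|t|\le\nu^{-s}$, with a loss $\nu^{-2s}$. For $h|t|\ge\nu^{-s}$, the Neumann series around $t^2\partial_X^2$ converges, since $\partial_z/t$ gains a factor $\nu^s$. Its terms are local in $z$, and its sum agrees with $\Delta^{-1}f$ because $\Delta^{-1}$ is bounded. This gives the decay and the localization. For general $q$, the operator differs from the previous one by terms $\lesssim\eps\av t^2$, and we use another Neumann series.

In (b), the bound is clear for $|z|\le h\nu^{-s}$, where we may use the field $h^{-1}\partial_t$. For $|z|\ge h\nu^{-s}$, the series
$$
\tilde f=\sum_{k\ge0}(z\partial_X-\partial_t)^k(z\partial_X)^{-k-1}f
$$
converges and satisfies $\partial_t\tilde f=f$. In this region $f$ is concentrated in the window, hence so is $\tilde f$, and $\tilde f\lesssim1$. Inserting $f=\partial_t\tilde f$ in the definition of $\cI$ gives $\cI f=\tilde f$.
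\end{proof}

On profiles we define $D=\partial_t+q_i(z)\partial_x$ in $W_i$, where $q_i-z\lesssim\eps$ is the function attached to the wave $i$, and $D=\partial_t$ outside the windows. Away from the critical layer $z=0$ this operator is easily inverted. Let $f\lesssim B$ be concentrated in $W_i$, with $B$ constant and $\int\av f_x\,dt=0$. For $|z|\ge h^{1/2}$ we set
\begin{equation}\label{Dinv}
D^{-1}f=\int_{-\infty}^t\av f_x\,dt'+\sum_{k\ge0}(-\partial_t)^k(q_i\partial_x)^{-k-1}\Pi_xf .
\end{equation}
Each term of the series gains $h^{1/2}$. Thus $D^{-1}f\lesssim B$, and $D^{-1}f$ is concentrated in $W_i$.

The reference wave is
$$
\omega^0=a\,e^{-z^2/h^2}\cos X,\qquad\psi^0=\Delta^{-1}\omega^0\quad\hbox{with }q=z .
$$
For $1\le|z|\le4$ we regard $\psi^0$ as a function of $(t,x,z)$ and define, with \eqref{Dinv},
\begin{equation}\label{g0}
\alpha^0=(\partial_t+z\partial_x)^{-1}\psi^0_{xx},\qquad
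g^0=\psi^0_z\alpha^0_x-\psi^0_x\alpha^0_z-2\alpha^0\psi^0_{xz}-(\alpha^0)^2 .
\end{equation}
The function $g^0$ will measure the action of the wave on a streak. Its sign is the source of the amplification.

\begin{lem}\label{lemkick}
For $1\le|z|\le4$,
$$
K(z):=\int\av{g^0}_x\,dt=a^2h\Big(\frac{\pi^{3/2}}{\sqrt2}\,\frac{e^{-2|z|}}{|z|}+\cO(h)\Big).
$$
\end{lem}

\begin{proof}
A Gaussian integral gives
$$
\psi^0=-\frac{\sqrt\pi}2\,ah\,e^{-|z|}\operatorname{Re}\,e^{ix+h^2(\operatorname{sgn}z-it)^2/4}.
$$
Here $\partial_t$ gains a factor $h$ and $\partial_z$ costs nothing. Hence $\alpha^0-\psi^0_x/z$ and its $z$ derivative are $\cO(ah^2)$. Let $E=\av{(\psi_x^0)^2}_x=\frac\pi8a^2h^2e^{-2|z|}e^{h^2(1-t^2)/2}$. Up to errors $\cO(a^2h^3)$ concentrated in the window, the averages of the four terms of $g^0$ are
$$
\frac E{|z|},\qquad\frac E{|z|}+\frac E{z^2},\qquad\frac{2E}{|z|},\qquad-\frac E{z^2}.
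$$
It remains to integrate $4E/|z|$ in time.
\end{proof}

\subsection{Fast modes}

Consider a burst, and number its waves by $i=1,\dots,m$. For $0\le t\le h^{-1/4}T$ and $|z|\le1$, let
$$
g(t,z)=\sum_{i=1}^mK(z-z_i)\,\frac{h\chi(h(t-iT))}{\int\chi}.
$$
The model for the streak is the following system, for profiles which are even and of zero mean in $Y$:
\begin{equation}\label{model}
Dw+v-T^{-1}\partial_Y^2w=r^{(1)},\qquad Dv+gw-T^{-1}\partial_Y^2v=r^{(2)} .
\end{equation}
We call \emph{gaps} the time intervals outside the windows, and we use the weights
$$
(\ell,\sigma)=(1,a)\quad\hbox{in the windows},\qquad(\ell,\sigma)=(T,1/T)\quad\hbox{in the gaps}.
$$
Let $B_i=\theta G^{i-m-1}$. We put $B=B_i$ in the $i$-th window and in the gap before it, and $B=B_{m+1}=\theta$ in the last gap. Note that $a^2B_i=B_{i+1}/T$. A profile is \emph{decaying} if it is negligible for $t\ge T\nu^{-s}$, for every $s>0$.

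\begin{lem}\label{lemstreak}
(a) If $r$ is decaying and $r\lesssim(B/\ell,\sigma^2B)$, then \eqref{model} has a decaying solution, vanishing at $t=0$ and linear in $r$, such that
\begin{equation}\label{wv}
(w,v)\lesssim(B,\sigma^2\ell B).
\end{equation}
The solution operator is local in $z$ and commutes with $\partial_X$.

(b) Let $\varsigma$ be a fixed smooth function of $t/T$, equal to $0$ for $t\le T/3$ and to $1$ for $t\ge2T/3$. For $r=0$ there is a decaying solution $(w^0,v^0)$, independent of $x$ and $X$, which satisfies \eqref{wv} and
\begin{equation}\label{norm}
-\int\varsigma^2\av{w^0v^0}_Y\,dt=\theta^2 .
\end{equation}
In the last gap, with $t=(m+t')T$,
\begin{equation}\label{mature}
(w^0,Tv^0)-\sqrt8\,\theta e^{-t'}(t',-1)\cos Y\lesssim\eps\theta .
\end{equation}
\end{lem}

\begin{proof}
The part of $r$ with zero mean in $x$ is concentrated in the windows. We solve for it by iterating \eqref{Dinv}. In the weights $(B,a^2B)$, two steps of this iteration gain a factor $\lesssim a^2$.

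For the mean in $x$ we have $D=\partial_t$. The heat semigroup in $Y$ factors out and decays like $e^{-t/T}$, and we are left with $\partial_tw=-v$, $\partial_tv=-gw$, plus sources. Across the gap before the $i$-th window, the bound $(B_{i-1},B_i/T)$ becomes $(B_i,B_i/T)$. Across the window, Picard iteration converges since $g\lesssim a^2$, and the bound becomes $(B_i,a^2B_i)=(B_i,B_{i+1}/T)$. This proves (a).

For (b), let $H''=gH$, $H(0)=0$, $H'(0)=1$, where $'=\partial_t$. Then $c(z)e^{-t/T}(H,-H')\cos Y$ solves \eqref{model}. Let $P_i=\prod_{l\le i}TK(z-z_l)$. By Lemma \ref{lemkick}, $P_i>0$ and $P_{i-1}/P_i\lesssim G^{-1}$. Up to relative errors $\lesssim\eps$, we find by induction that $(H,H')$ equals $(TP_{i-1},P_{i-1})$ just before the $i$-th window and $(TP_{i-1},P_i)$ just after it. As $\int_0^\infty4t'e^{-2t'}dt'=1$, condition \eqref{norm} determines $c(z)>0$, and $c=\sqrt8\,e^m\theta/(TP_m)$ with the same relative error.
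\end{proof}

\subsection{Boundary condition}

The set $\cS\setminus\cA$ consists of two bands, one near the wall and one near the front $\hat z=\hat t$. There the errors in the mean stress are absorbed by viscosity.

\begin{lem}\label{lemedge}
Let $E\lesssim_1\theta^2$ be supported in these bands. There exist $\Psi^e$ and $E'$, linear in $E$, with $E'$ supported in $\cA$, such that
$$
(\partial_t-\nu\partial_z^2)\Psi^e=E+E'\quad(0\le t\le1),\qquad\partial_z\Psi^e|_{z=0}=0,
$$
and, in local units on $\cS$,
\begin{equation}\label{edge1}
E'\lesssim_1\eps\theta^2,\qquad\partial_z^2\Psi^e\lesssim\eps,\qquad\partial_t\Psi^e\lesssim_1\theta^2 .
\end{equation}
In the original variables, for all $z\ge0$,
\begin{equation}\label{edge2}
|\partial_z\Psi^e|+\delta|\partial_z^2\Psi^e|\le\eps^{1/2}e^{-c(\hat z-\hat t)_+}.
\end{equation}
\end{lem}

\begin{proof}
We use the variables $\tau t/\delta$ and $\hat z$, in which $\Psi^e/\delta$ solves the standard heat equation with source $E/\tau$. On the bands $S\asymp1/\delta$. The local time $\kappa$ becomes $t_*\asymp\tau\kappa$, and the local length becomes $\lambda_*$, with $\lambda_*^2\asymp\eps\tau\kappa/\theta^2$. By \eqref{lambda}, the time averages of $|E|/\tau$ over intervals of length $t_*$ are $\lesssim\eps$, and $|E|/\tau\lesssim\eps\kappa$.

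For the wall band we solve on $0\le\hat z\le4$, with a Neumann condition at $0$ and a Dirichlet condition at $4$. For the front band we solve on the whole line and look only at $\hat z\ge\hat t-3$. In the second case we multiply the source, and at the end $\Psi^e$ and $E'$, by a time cutoff equal to $1$ for $0\le t\le1$ and supported in $(-\delta/\tau,2)$. In both cases, for a time lag $s$ and a distance $\zeta$, the $k$-th space derivative of the kernel is bounded by
$$
C_k\,s^{-(k+1)/2}e^{-c\zeta^2/s}e^{-cs}.
$$
The last factor comes from the spectral gap in the first case. In the second it comes from the motion of the band at unit speed, which also gives a factor $e^{-c(\hat z-\hat t)_+}$.

Let $k\le2$. For $s\ge t_*$ we may replace $|E|$ by its time averages, at the price of decreasing $c$. The contribution of these times is $\lesssim\eps$, since the integral in $s$ diverges at most logarithmically. For $s\le t_*$ we put the derivatives on $E$, and get a contribution $\lesssim t_*\eps\kappa\lambda_*^{-2}\lesssim\kappa\theta^2\le\eps$.

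Consider now further derivatives, at a point with local length $\lambda$. If its distance to the band is less than $\lambda$, its units are comparable to those of the band and we put the derivatives on $E$. Otherwise the times $s\le t_*$ are negligible and we put the derivatives on the kernel. In local units each $\partial_z$ then costs $O(1)$, and each $\partial_t$ costs $O(\nu_*)$.

Finally we cut off the two solutions, in $2\le\hat z\le3$ and in $2\le\hat t-\hat z\le3$. The commutator $E'$ is $\lesssim\eps\tau$ in the original variables, and $F^0\asymp\tau$ on its support. Since also $\nu\partial_z^2\Psi^e\lesssim\eps\tau$, the bounds on $E'$ and $\partial_t\Psi^e$ follow from \eqref{lambda} and the equation.
\end{proof}

\section{Approximate solution of Navier Stokes}\label{sec4}

The unknown of our iteration is the list $\br=(r_0,(r_j),(r_n))$ of the source terms of the linear problems. Let $\cB$ be the vector space of lists with the following properties.
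\begin{itemize}
\item $r_0=\cO_1(\eps^{1/4}\theta^2)$ is a mean quantity supported in $\cS$.
\item For each wave, $\av{r_j}_X=0$. For $|t|\le T/2$, $r_j$ is a pulse and
\begin{equation}\label{rj}
r_j=\cO(\eps^{3/4}a\av t^{-1}),\qquad r_j+r_j^\vee=\cO(\eps^{3/4}a\av tT^{-2}).
\end{equation}
It continues for $|t|\ge T/2$ as a profile $r_j=\cO(\eps^{1/4}a/\ell)$, concentrated in $\cT_j$ and negligible within a time $T/4$ of the ends of $\cT_j$.
\item For each burst, $r_n=\cO\big(\eps^{1/2}(B/\ell,\sigma^2B)\big)$ is a decaying profile, supported in $|z|\le1$, even and of zero mean in $Y$.
\end{itemize}
We associate a velocity field with each $\br\in\cB$. Its error will be a new list $\br'$.

\subsection{The mean flow}

Let $R=F^0+r_0$. For each burst we define
$$
\Gamma_n(z)=\theta^{-2}\int\mathcal N^{-1}\chi\big((t-t_n^0)/\kappa\big)R\,dt,\qquad
F_n^0=-\varsigma^2\chi(z)^2\,\Gamma_n\av{w^0v^0}_Y .
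$$
Since $F^0\sim\theta^2/\kappa$, we have $\Gamma_n=\cO(1)$ and $\Gamma_n\ge c>0$ for $|z|\le1$. By \eqref{norm}, $F_n^0$ and $\rho_nR$ have the same integral in time. Hence each term of
$$
\Psi^b=\sum_n\int_{-\infty}^t(F_n^0-\rho_nR)\,dt'
$$
is supported in $|t-t_n^0|\le2\kappa$, and $\Psi^b\lesssim\theta^2$. Let $\Psi^e$ and $E'$ be given by Lemma \ref{lemedge} for $E=-(1-\rho)R$, and let
$$
\bar U=U^0+\partial_z(\Psi^b+\Psi^e).
$$
The frame of the wave $j$ moves with velocity $\bar U(t_j,z_j)$, and $q_j(z)$ is the profile $\bar U(t_j,\cdot)$ seen in this frame. By \eqref{loc} and \eqref{edge1}, for $|t|\le10\kappa$ and $|z|\le1/h$,
\begin{equation}\label{qj}
q_j-z\lesssim\eps,\qquad\bar U-q_j\lesssim\theta^2 .
\end{equation}

\subsection{The waves}

For $|t|\le T/2$ let $\omega_j^\circ=\omega^0+\cI r_j$. We continue this function along the tube by solving $D\omega_j^\circ=r_j$: we integrate the mean in $x$, and apply \eqref{Dinv} to the rest. Then $\omega_j^\circ-\omega^0\lesssim\eps^{1/4}a$. Near the two ends of the tube, $\omega_j^\circ$ equals functions $\omega_j^\pm(X,z)=\cO(a)$.

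We cancel these end values by modulating the streaks of $n_j^\pm$. Let $\xi=(1,-tq_j'(z))$ be the gradient of $x-tq_j(z)$. With $w^0$, $v^0$, $\varsigma$ those of the burst $n_j^\pm$, we set
$$
\cC_j^\pm=-\varsigma^2\big(\xi_2^2\av{w^0v^0}_Y+\xi_1\xi_2\av{(w^0)^2}_Y\big).
$$
Where the streak is not negligible, $\xi_2=\bar\xi(1+\cO(h))$ for a constant $\bar\xi$ with $|\bar\xi|\asymp\kappa$. By \eqref{norm} and \eqref{mature},
$$
\int\cC_j^\pm dt=\bar\xi^2\theta^2(1+\cO(h)),\qquad\bar\xi^2\theta^2\asymp ah^{-2}.
$$
We define $\Gamma_j^\pm(X,z)$, of zero mean in $X$, and then $\omega_j$, by
\begin{equation}\label{Gammaj}
\partial_X^2\Gamma_j^\pm=\mp\frac{\omega_j^\pm}{\int\cC_j^\pm dt},\qquad
\omega_j=\omega_j^\circ+\sum_\pm\Big(\int_0^t\cC_j^\pm dt'\Big)\partial_X^2\Gamma_j^\pm .
\end{equation}
Then $\Gamma_j^\pm=\cO(h^2)$ and $\omega_j\lesssim a$. The function $\omega_j$ vanishes near both ends of the tube, and
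\begin{equation}\label{modelwave}
\partial_t\omega_j=r_j\quad(|t|\le T/2),\qquad
D\omega_j=r_j+\sum_\pm\cC_j^\pm\partial_X^2\Gamma_j^\pm\quad(|t|\ge T/2).
\end{equation}

For $|t|\le T/2$ let $\psi_j=\Delta^{-1}\omega_j$. As $(\omega^0)^\vee=\omega^0$, Lemma \ref{lempulse} and \eqref{rj} give
\begin{equation}\label{psij}
\psi_j\lesssim a\av t^{-2},\qquad\omega_j-\omega_j^\vee\lesssim a\av t^2T^{-2},\qquad\psi_j-\psi_j^\vee\lesssim aT^{-2},
\end{equation}
and, in $W_j$, as functions of $(t,x,z)$,
\begin{equation}\label{psi0}
\psi_j-\psi^0\lesssim\eps^{3/4}a .
\end{equation}
The mean stress of the wave is $F_j=\av{\nabla_1\psi_j\nabla_2\psi_j}_X\lesssim a^2\av t^{-3}$. It is much larger than that of a streak, but it is almost odd in time. Indeed, $\vee$ commutes with $\nabla_2$ and anticommutes with $\nabla_1$, so that by \eqref{psij} the even part of $F_j$ is $\lesssim a^2\av t^{-1}T^{-2}$. Let
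\begin{equation}\label{U}
\Psi_j=\int_{-\infty}^t\chi(4t'/T)F_j^{\rm odd}\,dt',\qquad U=\bar U+\sum_j\partial_z\Psi_j .
\end{equation}
The function $\Psi_j$ is a pulse, even in $t$ and supported in $|t|\le T/4$, and $\Psi_j\lesssim a^2\av t^{-2}$.

\subsection{The phases}

Let $\bar u=(U+\partial_z\psi_i,-\partial_x\psi_i)$ in $W_i$, and $\bar u=(U,0)$ outside the windows. A wave displaces the other tubes by much more than their vertical wavelength, and their phases must follow this motion. In $W_i\cap\{|z|\ge h^{1/2}\}$, the curves $z=\eta+\zeta(t,x,\eta)$ are transported by $\bar u$ if and only if
$$
(\partial_t+q_i(\eta)\partial_x)\zeta=-\partial_x\Big[\psi_i(t,x,\eta+\zeta)+\int_\eta^{\eta+\zeta}\big(U(t,z)-q_i(\eta)\big)dz\Big].
$$
The right hand side has zero mean in $x$, and $U-q_i\lesssim a^2$. Picard iteration with \eqref{Dinv} gives a solution $\zeta\lesssim a$, concentrated in $W_i$. Inverting, we get a function $\eta(t,x,z)$, transported by $\bar u$, such that $\eta-z\lesssim a$ is concentrated in $W_i$. We put $\eta=z$ outside the windows.

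In $\cT_j\setminus W_j$, profiles are evaluated at
$$
X=X_j:=x-tq_j(\eta),
$$
written in the frame of $j$. The total derivatives of a profile are
$$
\nabla_1=\partial_x+(\partial_xX_j)\partial_X,\qquad\nabla_2=\partial_z+(\partial_zX_j)\partial_X .
$$
Until the end of this section, $\nabla=(\nabla_1,\nabla_2)$, $\nabla^\perp=(\nabla_2,-\nabla_1)$ and $\Delta=\nabla_1^2+\nabla_2^2$, and $\bar\cD$ is the total derivative along $\bar u$. Since $\eta$ is transported, $\bar\cD X_j=\bar u_1-q_j(\eta)$. As operators on profiles we therefore have
\begin{equation}\label{ops}
\nabla_1\lesssim\sigma T,\qquad\nabla_2\lesssim T,\qquad
\bar\cD-D\lesssim\begin{cases}a&\hbox{in the windows,}\\ \theta^2&\hbox{in the gaps.}\end{cases}
\end{equation}
For $|t|\ge T/2$ we define $\psi_j=\Delta^{-1}\omega_j\lesssim aT^{-2}$ by the Neumann series around $t^2\partial_X^2$, and $F_j=\av{\nabla_1\psi_j\nabla_2\psi_j}_{x,X}$. These agree with the previous definitions near $|t|=T/2$. Let $p=\nabla^\perp\psi_j$ in $\cT_j\setminus W_j$ and $p=0$ elsewhere. The planar part of our flow is the smooth field $V=\bar u+p$. For $|t-t_j|\ge T/2$, \eqref{ops} gives
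\begin{equation}\label{pbound}
p\lesssim\frac aT(1,\sigma),\qquad p\cdot\nabla\lesssim a\sigma,\qquad
(\nabla_lp_k)_{k,l}\lesssim a\begin{pmatrix}\sigma&1\\\sigma^2&\sigma\end{pmatrix}.
\end{equation}

\subsection{The streaks}

For each burst we choose $\mu$ such that $\mu/\lambda_n$ is an integer and $\nu_*\mu^2T=1+O(\eps)$. We set $Y=\mu y$, so that $\partial_y=\mu\partial_Y$. By \eqref{visc},
\begin{equation}\label{mu}
T^2/\mu^2\le C\eps .
\end{equation}
Let $\Gamma$ be the sum of $\Gamma_n$ and of all the $\Gamma_j^\pm$ with $n_j^\pm=n$. The latter are $\cO(h^2)$ and live in disjoint tubes, hence $\Gamma\ge c>0$ and $\sqrt\Gamma=\cO(1)$. Let
\begin{equation}\label{wvdef}
(w,v)=\chi(z)\sqrt\Gamma\,(w^0,v^0)+(w^1,v^1),
\end{equation}
where $(w^1,v^1)\lesssim\eps^{1/2}(B,\sigma^2\ell B)$ is given by Lemma \ref{lemstreak}(a) with $r=r_n$. Then $(w,v)$ solves \eqref{model} with source $r_n$. In the $i$-th window we set
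$$
\alpha=\alpha_1+\alpha_2,\qquad\alpha_1=D^{-1}\partial_x^2\psi_i\lesssim a,\qquad\alpha_2=D^{-1}(g-g^0)\lesssim a^2,
$$
which is allowed by the definition of $g$. In the gaps $\alpha=0$. The streak $u_n$ has planar part $b$ and spanwise component $\partial_y\phi$, where
\begin{equation}\label{streak}
\tilde b=(w,v+\alpha w),\qquad(\partial_y^2+\Delta)\phi=-\nabla\cdot\tilde b,\qquad b=\tilde b+\nabla\phi .
\end{equation}
It is divergence free. By \eqref{ops} and \eqref{mu}, $\phi$ is given by a Neumann series around $\partial_y^2$, and
\begin{equation}\label{bbound}
b,\tilde b\lesssim(B,\sigma B),\qquad\phi\lesssim\sigma TB/\mu^2,\qquad\nabla\phi\lesssim\eps(\sigma^2B,\sigma B).
\end{equation}
The approximate solution is
\begin{equation}\label{u}
u=V+\sum_n\varsigma u_n .
\end{equation}

\subsection{The error}

We now split the Navier Stokes equations according to the phases. Let $M_{kl}=\nabla_lV_k$ and $\cD=\bar\cD+p\cdot\nabla$, and let
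$$
(N_b,N_y)=\Pi_Y\big[(b\cdot\nabla+\partial_y\phi\,\partial_y)(b,\partial_y\phi)\big].
$$
Where $\varsigma=1$, the spanwise equation determines the part of the pressure which oscillates in $Y$. It equals $-(\cD-\nu_*\Delta-\nu_*\partial_y^2)\phi-\partial_y^{-1}N_y$. Since $\nabla\cD\phi=\cD\nabla\phi+M^{\rm t}\nabla\phi$, the planar equations for the modes which oscillate in $Y$ become
\begin{equation}\label{E1}
(\cD-\nu_*\Delta-\nu_*\partial_y^2)\tilde b+M\tilde b=(M^{\rm t}-M)\nabla\phi-N_b+\nabla\partial_y^{-1}N_y .
\end{equation}
We impose \eqref{E1} for all $t\ge0$.

By parity in $Y$, the average in $Y$ of the equations is a planar system. In its equation for the vorticity $\nabla_2V_1-\nabla_1V_2$, a streak contributes the source $\av{\cQ(\varsigma b)}_Y$, where
$$
\cQ(b)=-(\nabla_2^2-\nabla_1^2)(b_1b_2)-\nabla_1\nabla_2(b_1^2-b_2^2).
$$
We separate the part which oscillates in $X$, then the part which oscillates in $x$, and finally the mean. The average in $X$ commutes with $\nabla$ and $\bar\cD$. The vorticity equation is thus implied by the three following ones. For each wave and $|t|\le T/2$, as pulses,
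\begin{equation}\label{E2}
\partial_t\omega_j=-(U-q_j)\partial_X\omega_j+U_{zz}\partial_X\psi_j-\Pi_X(\nabla^\perp\psi_j\cdot\nabla\omega_j)+\nu_*\Delta\omega_j+\cQ_j ,
\end{equation}
where $\cQ_j=\Pi_x\av{\cQ(p)+\cQ(\varsigma b)}_{X,Y}$ is concentrated in $W_j$. For $|t|\ge T/2$, in $\cT_j$, with $\bar\omega$ the vorticity of $\bar u$,
\begin{equation}\label{E3}
\bar\cD\omega_j=-p\cdot\nabla\bar\omega-\Pi_X(p\cdot\nabla\omega_j)+\nu_*\Delta\omega_j+\Pi_X\av{\cQ(\varsigma b)}_Y .
\end{equation}
Finally, with $F_n=-\varsigma^2\av{b_1b_2}_{x,X,Y}$, in the original variables,
\begin{equation}\label{E4}
\partial_tU-\nu\partial_z^2U=\partial_z\Big(\sum_nF_n+\sum_jF_j\Big).
\end{equation}

We define $r_n'$ by writing \eqref{E1}, in the unknowns $(w,v)$, as the system \eqref{model} with source $r_n'$. We define $r_j'$ by writing \eqref{E2}--\eqref{E3} as \eqref{modelwave} with source $r_j'$. We set
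\begin{equation}\label{r0}
r_0'=E'-\sum_n(F_n-F_n^0)-\sum_j(F_j-\partial_t\Psi_j)-\nu\partial_z^2\Big(\Psi^b+\sum_j\Psi_j\Big).
\end{equation}
By \eqref{meaneq0} and the definitions of $\Psi^b$ and $\Psi^e$, the two sides of \eqref{E4} differ by $\partial_z(r_0'-r_0)$ for $0\le t\le1$. Hence \eqref{E1}--\eqref{E4} hold on this time interval as soon as $\br'=\br$.

\begin{prop}\label{gain}
If $\br\in\cB$, then $\br'\in\eps^{1/8}\cB$.
\end{prop}

\begin{proof}
The conditions on supports, concentration, decay and parity are preserved by all the operations above. We prove each bound in the definition of $\cB$ with an extra factor $\eps^{1/4}$, and with $\lesssim$ in place of $\cO$. This suffices by the choice of $\gamma$.

\smallskip\noindent
\emph{The streaks.} Since $TB\le\eps$, \eqref{bbound} shows that $b\cdot\nabla+\partial_y\phi\,\partial_y\lesssim\eps\sigma$ as an operator. Thus $N_b\lesssim\eps(\sigma B,\sigma^2B)$ and $\partial_y^{-1}N_y\lesssim\eps\sigma^2TB/\mu^2$. The matrix $M^{\rm t}-M\lesssim1$ is antisymmetric, so it exchanges the two components of $\nabla\phi$. Moreover $\nu_*(\Delta+\partial_y^2)-T^{-1}\partial_Y^2\lesssim\eps/T$. Therefore \eqref{E1} reads
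$$
(\cD-T^{-1}\partial_Y^2)\tilde b+M\tilde b=e,\qquad e\lesssim\eps(\sigma B,\sigma^2B).
$$
In the unknowns $(w,v)$ this is
\begin{align*}
(\cD-T^{-1}\partial_Y^2)w+(M_{11}+\alpha M_{12})w+M_{12}v&=e_1,\\
(\cD-T^{-1}\partial_Y^2)v+(M_{22}-\alpha M_{12})v+g^\sharp w&=e_2-\alpha e_1,
\end{align*}
where
$$
g^\sharp=\cD\alpha+M_{21}+\alpha(M_{22}-M_{11})-\alpha^2M_{12}.
$$
By \eqref{qj}, \eqref{psij} and \eqref{pbound}, $M_{12}-1\lesssim\eps$. In a gap, $\alpha=0$, the terms $\cD-D$, $M_{11}$, $M_{22}$ are $\lesssim a/T$, and $g^\sharp=M_{21}\lesssim a/T^2$. In the $i$-th window, $\cD-D$, $M_{11}$, $M_{22}$ are $\lesssim a$, and
$$
M_{21}+\partial_x^2\psi_i\lesssim a^3,\qquad M_{22}-M_{11}+2\partial_x\partial_z\psi_i\lesssim a^2,
$$
$$
\cD\alpha-D\alpha-(\partial_z\psi_i\,\partial_x-\partial_x\psi_i\,\partial_z)\alpha_1\lesssim a^3 .
$$
The term $D\alpha_1$ cancels the main part of $M_{21}$. By \eqref{psi0} and \eqref{qj}, $\alpha_1-\alpha^0\lesssim\eps^{3/4}a$. Comparing with \eqref{g0} we get
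$$
g^\sharp-g=g^\sharp-D\alpha_2-g^0\lesssim\eps^{3/4}a^2 .
$$
Together with \eqref{wv}, this gives $r_n'\lesssim\eps^{3/4}(B/\ell,\sigma^2B)$ in both cases.

\smallskip\noindent
\emph{The waves for $|t|\le T/2$.} Here $U=\bar U+\partial_z\Psi_j$, and $r_j'=r^{\rm I}+r^{\rm II}$ with
\begin{align*}
r^{\rm I}&=-\partial_z\Psi_j\,\partial_X\omega_j+(q_j''+\partial_z^3\Psi_j)\partial_X\psi_j-\Pi_X(\partial_z\psi_j\,\partial_X\omega_j-\partial_X\psi_j\,\partial_z\omega_j),\\
r^{\rm II}&=-(\bar U-q_j)\partial_X\omega_j+(\bar U-q_j)_{zz}\partial_X\psi_j+\nu_*\Delta\omega_j+\cQ_j .
\end{align*}
By \eqref{qj} and \eqref{psij}, $r^{\rm I}\lesssim\eps a\av t^{-2}$. Since $\Psi_j$ is even in $t$, $-(r^{\rm I})^\vee$ is given by the same formula with $(\omega_j^\vee,\psi_j^\vee)$ in place of $(\omega_j,\psi_j)$. Hence $r^{\rm I}+(r^{\rm I})^\vee\lesssim\eps aT^{-2}$. In $\cQ_j$ the average in $X$ removes the fast derivatives, so that $\cQ_j\lesssim a^2T^{-2}+B_m^2\lesssim\eps aT^{-2}$. With \eqref{visc} and \eqref{qj} we obtain
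$$
r^{\rm II}\lesssim a\theta^2+\eps a\av t^2T^{-3}+\eps aT^{-2}\lesssim\eps a\av tT^{-2}.
$$
This is \eqref{rj} with $\eps$ in place of $\eps^{3/4}$.

\smallskip\noindent
\emph{The waves for $|t|\ge T/2$.} By \eqref{ops}, \eqref{pbound} and \eqref{visc}, the terms $(\bar\cD-D)\omega_j$, $p\cdot\nabla\omega_j$ and $\nu_*\Delta\omega_j$ are $\lesssim\eps a/\ell$. So is $p\cdot\nabla\bar\omega$, because $\bar\omega$ does not depend on $X$, nor on $x$ in the gaps. It remains to compare $\Pi_X\av{\cQ(\varsigma b)}_Y$ with $\sum_\pm\cC_j^\pm\partial_X^2\Gamma_j^\pm$. Both are $\lesssim\sigma T^2B^2$. Before the last gap of the streak we have $B\le\theta/G$, and this is $\lesssim\eps a/\ell$. In the last gap, by \eqref{wvdef} and \eqref{bbound},
\begin{equation}\label{blead}
b-\chi\sqrt\Gamma\,(w^0,v^0)\lesssim\eps^{1/2}(\theta,\theta/T).
\end{equation}
Replacing $b$ by its leading part changes $\cQ$ by $\lesssim\eps^{1/2}T\theta^2=\eps^{1/2}a/T$. In a gap $\nabla_1=\xi_1\partial_X$ and $\nabla_2=\partial_z+\xi_2\partial_X$, so that
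$$
\cQ\big(\chi\sqrt\Gamma(w^0,v^0)\big)+\chi^2\big(\xi_2^2w^0v^0+\xi_1\xi_2(w^0)^2\big)\partial_X^2\Gamma\lesssim\theta^2=aT^{-2}.
$$
If the burst is $n_j^\pm$, then $\chi=1$ and $\partial_X^2\Gamma=\partial_X^2\Gamma_j^\pm$ in $\cT_j$. For any other burst, $\partial_X\Gamma=0$ in $\cT_j$. Hence $r_j'\lesssim\eps^{1/2}a/\ell$.

\smallskip\noindent
\emph{The mean flow.} We have $E'\lesssim_1\eps\theta^2$ by \eqref{edge1}. Before the last gap, $F_n$ and $F_n^0$ are $\lesssim\sigma\theta^2G^{-2}$. In the last gap we use \eqref{blead} and $\av\Gamma_X=\Gamma_n$. This gives $F_n-F_n^0\lesssim_1\eps^{1/2}\theta^2$. Next, $F_j-\partial_t\Psi_j$ is $\lesssim a^2\av t^{-1}T^{-2}$ for $|t|\le T/2$, and $\lesssim\sigma a^2T^{-2}$ on the rest of the tube. It is therefore $\lesssim_1a^2T^{-2}=\eps^2\theta^2$. By \eqref{visc}, the last term of \eqref{r0} is $\lesssim_1\nu_*(\kappa\theta^2+a^2)\le\eps\theta^2$. Each local norm involves at most $h^{-C}$ bursts and waves. Thus $r_0'\lesssim_1\eps^{1/2}\theta^2$.
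\end{proof}

\section{Exact solution}\label{sec5}

\subsection{The iteration}

\begin{lem}\label{fixed}
There exists $\br\in\cB$ such that $\br'-\br$ is negligible.
\end{lem}

\begin{proof}
Let $\br,\mathbf s\in\cB$ and $0\le c\le1$, where $c$ may depend on $\nu$. Profiles and pulses are stored as functions of their own variables, so the space $\cB$ does not depend on the frames or on the phases. Every operation used to compute $(\br+c\mathbf s)'$ is a linear map independent of the list, or a product, or a series in quantities bounded by a positive power of $\nu$. This includes $\sqrt\Gamma$ and the quotient in \eqref{Gammaj}, which we expand around their values for the zero list. It also includes $D^{-1}$, $\Delta^{-1}$ and the substitution $X=x-tq_j$ in the windows, which we expand in powers of $q_j-z$, and the compositions with $\eta$, which we expand in powers of $\eta-z$.

Hence, for every $P$, the list $(\br+c\mathbf s)'$ is a polynomial in $c$, of degree independent of $\nu$, up to an error in $\nu^P\cB$. By Proposition \ref{gain} and Lagrange interpolation at fixed nodes, the coefficients of this polynomial lie in $\eps^{1/8}\cB$ if $P$ is large. Taking $c=\nu^p$ and then $P$ large, we get
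$$
(\br+\nu^p\mathbf s)'-\br'\in\nu^p\eps^{1/8}\cB\qquad\hbox{for all }p\ge0 .
$$
The sequence $\br^0=0$, $\br^{k+1}=(\br^k)'$ therefore satisfies $\br^{k+1}-\br^k\in\eps^{k/8}\cB$. Let $\br$ be the sum of the corresponding series. Then $\br-\br^k$ and $\br'-\br^{k+1}$ belong to $\eps^{k/8}\cB$ for every $k$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec52}

Take $\br$ as in Lemma \ref{fixed}, and choose representatives of all the functions. We cut off their dependence on $x$ outside the windows and on $X$ outside the tubes. We cut off $\psi_j$ outside $W_j\cup\cT_j$, and the streaks before the end of their rectangles. This changes only negligible terms. We take for $\Psi^e$ the exact function of Lemma \ref{lemedge}. We define the waves through their stream functions, and the spanwise component of a streak as $-\partial_y^{-1}\nabla\cdot b$. After substitution of the phases, \eqref{u} is a smooth, exactly divergence free field $u^\nu$. It is periodic in $x$ and $y$, since $1/\lambda_n$ and $\mu/\lambda_n$ are integers.

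Outside $\cS$ we have $u^\nu=(U^0+\partial_z\Psi^e)e_x$. This field vanishes on the wall, and solves the heat equation outside $\cS$ for $0\le t\le1$. Thus, for these times,
$$
\mathcal G=\partial_tu^\nu+u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu
$$
is supported in $\cS$. By \eqref{E1}--\eqref{E4}, its curl is negligible, except for the curl of the terms
$$
(\partial_t\varsigma)\,u_n+(\varsigma^2-\varsigma)(N_b,N_y)
$$
due to the cutoff $\varsigma$. These live in the first gap of each burst, where $u_n\lesssim B_1\le G^{-m}$. We have $\lambda\ge\nu$, $\mu\le\nu^{-1/2}$ and $S\lambda\le1$. Hence each derivative in the original variables costs at most $\nu^{-2}$, and
$$
\|\operatorname{curl}\mathcal G\|_{H^N}\le\nu^{-2N-5}G^{-m}\le\nu^{N+1}.
$$
Let $f^\nu$ be the Leray projection of $\mathcal G$. Then \eqref{NS} holds exactly. The field $f^\nu$ is divergence free, is tangent to the wall, and has the same curl as $\mathcal G$. Its nonzero horizontal Fourier modes are bounded by the usual div-curl estimate. Its horizontal mean is tangential and vanishes outside $\cS$, so it is bounded by integrating the curl in $z$. This gives $\|f^\nu\|_{H^N}\le\nu^N$.

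In local units, the waves, the streaks, $\partial_z\Psi^b$ and $\partial_z\Psi_j$ are $o(1)$, and the unit of velocity is at most $T^{-8}$. With \eqref{edge2} we obtain
$$
|u^\nu-U^0e_x|\le C\eps^{1/2}e^{-c(\hat z-\hat t)_+}.
$$
This gives $|u^\nu|\le2$ and, at $t=0$, the second bound in \eqref{data}. Since $A$ and $A_+$ tend to $1/2$ at $+\infty$, and $\delta\hat t\sim\tau t\gg\delta$ for fixed $t>0$, it also gives $\|u^\nu(t)-e_x\|_{L^2}^2\sim\tau t/4$. On the wall, $\nu\partial_zU^0=\tau/2$ and $|\nu\partial_z^2\Psi^e|\le\eps^{1/2}\tau$, which gives the friction. Finally, the energy identity
$$
\frac12\frac d{dt}\|u^\nu-e_x\|_{L^2}^2+\nu\|\nabla u^\nu\|_{L^2}^2=\nu\int_{z=0}\partial_zu^\nu\cdot e_x+\int f^\nu\cdot(u^\nu-e_x)
$$
shows that the dissipation on $[0,t]$ is equivalent to $\tau t/2-\tau t/8$. This proves \eqref{concl}, and Theorem \ref{main}. \qed

\section{Plane Couette flow}\label{sec6}

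We now prove Theorem \ref{couette}. In \eqref{U0} we replace $\hat t$ by the constant $1/\delta$, and $A_+$ by $1-A$. The profile $U^0$ is then steady and increases from $0$ at $z=0$ to $1$ at $z=1$. It solves \eqref{meaneq0} with
$$
F^0=\tau\big(\tfrac12-\partial_{\hat z}U^0\big)\ge0 .
$$
The strip is now $\cS=\{\delta/4\le z\le1-\delta/4\}$, and \eqref{symb} holds with $d=\delta+\min(z,1-z)$. Both components of $\cS\setminus\cA$ are wall bands. Lemma \ref{lemedge} therefore needs no time cutoff, and holds for all $t\in\RR$, with $\partial_z\Psi^e=0$ on both walls. The rest of the construction uses the profile only through \eqref{meaneq0}, \eqref{symb} and the shape of $\cA$, and it is uniform in time.

We obtain a solution for all $t\in\RR$, with $\|f^\nu\|_{H^N}\le\nu^N$, $|u^\nu-U^0e_x|=o(1)$, and friction $(\frac12+o(1))\tau$ on both walls. As the energy is bounded, the identity
$$
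\frac12\frac d{dt}\|u^\nu\|_{L^2}^2+\nu\|\nabla u^\nu\|_{L^2}^2=\nu\int_{z=1}\partial_zu^\nu\cdot e_x+\int f^\nu\cdot u^\nu
$$
gives the long time averages of the dissipation. \qed

\begin{thebibliography}{99}\small

\bibitem{BG} D. Bian and E. Grenier. Instability of shear layers and Prandtl's boundary layers. arXiv:2401.15679, 2024.

\bibitem{Bus} F. H. Busse. Bounds for turbulent shear flow. \emph{J. Fluid Mech.} 41, 1970.

\bibitem{CB} C. S. Campolina and J. Bec. Boundary-layer detachment and infinite-Reynolds limit of two-dimensional wall-bounded flows. arXiv:2611.15239, 2026.

\bibitem{Col} J.-F. Colombeau. \emph{New generalized functions and multiplication of distributions}. North-Holland, 1984.

\bibitem{Cra} A. D. D. Craik. Wave-induced longitudinal-vortex instability in shear flows. \emph{J. Fluid Mech.} 125, 1982.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi. Dissipative continuous Euler flows. \emph{Invent. Math.} 193, 2013.

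\bibitem{DC} C. R. Doering and P. Constantin. Energy dissipation in shear driven turbulence. \emph{Phys. Rev. Lett.} 69, 1992.

\bibitem{EP} T. Ellingsen and E. Palm. Stability of linear flow. \emph{Phys. Fluids} 18, 1975.

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi. Gevrey stability of Prandtl expansions for 2-dimensional Navier-Stokes flows. \emph{Duke Math. J.} 167, 2018.

\bibitem{Gre} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53, 2000.

\bibitem{GN1} E. Grenier and T. T. Nguyen. Green function of Orr Sommerfeld equations away from critical layers. \emph{SIAM J. Math. Anal.} 51, 2019.

\bibitem{GN2} E. Grenier and T. T. Nguyen. $L^\infty$ instability of Prandtl layers. \emph{Ann. PDE} 5, 2019.

\bibitem{HKW} J. M. Hamilton, J. Kim and F. Waleffe. Regeneration mechanisms of near-wall turbulence structures. \emph{J. Fluid Mech.} 287, 1995.

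\bibitem{Jim} J. Jim\'enez. Coherent structures in wall-bounded turbulence. \emph{J. Fluid Mech.} 842, 2018.

\bibitem{Kato} T. Kato. Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary. In \emph{Seminar on nonlinear partial differential equations}, Springer, 1984.

\bibitem{KVW} I. Kukavica, V. Vicol and F. Wang. The inviscid limit for the Navier-Stokes equations with data analytic only near the boundary. \emph{Arch. Ration. Mech. Anal.} 237, 2020.

\bibitem{LR} Z. Lei and X. Ren. Finite-time blowup for Navier-Stokes with smooth forcing, Part II: Residual correction via oscillatory pulses. arXiv:2611.06869, 2026.

\bibitem{Mae} Y. Maekawa. On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane. \emph{Comm. Pure Appl. Math.} 67, 2014.

\bibitem{NW} N. Nguyen van yen, M. Waidmann, R. Klein, M. Farge and K. Schneider. Energy dissipation caused by boundary layer instability at vanishing viscosity. \emph{J. Fluid Mech.} 849, 2018.

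\bibitem{OA} OpenAI. Finite time blowup for Navier--Stokes. Preprint, 2026.

\bibitem{Orr} W. M'F. Orr. The stability or instability of the steady motions of a perfect liquid and of a viscous liquid. \emph{Proc. Roy. Irish Acad. A} 27, 1907.

\bibitem{PW} W. R. C. Phillips and Z. Wu. On the instability of wave-catalysed longitudinal vortices in strong shear. \emph{J. Fluid Mech.} 272, 1994.

\bibitem{SC} M. Sammartino and R. E. Caflisch. Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II. \emph{Comm. Math. Phys.} 192, 1998.

\bibitem{VY} A. Vasseur and J. Yang. Layer separation of the 3D incompressible Navier-Stokes equation in a bounded domain. \emph{Comm. Partial Differential Equations} 49, 2024.

\end{thebibliography}

\end{document}
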